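\documentclass{amsart}
\usepackage{amssymb}
\usepackage[hidelinks]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\hd}{\dim_{\textup{H}}}
\newcommand{\pd}{\dim_{\textup{P}}}
\newcommand{\ubd}{\overline{\dim}_{\textup{B}}}
\newcommand{\lbd}{\underline{\dim}_{\textup{B}}}
\newcommand{\uid}{\overline{\dim}_{\,\theta}}
\newcommand{\lid}{\underline{\dim}_{\,\theta}}
\newcommand{\wt}{\widetilde}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\numberwithin{equation}{section}

\begin{document}
\title[Sharp Exceptional Set Estimates]{Sharp Exceptional Set Estimates for Intermediate Dimensions of Projections}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Burrell, Falconer and Fraser proved that the intermediate dimensions of almost every projection of a set $E\subset\R^n$ onto an $m$-dimensional subspace are given by a dimension profile of $E$. We find the optimal bound for the Hausdorff dimension of the set of subspaces where the projection falls short of a profile by more than a given amount. The bound holds, and is sharp, for all $1\le m<n$, all $\theta\in[0,1]$, and both lower and upper dimensions. One special case answers a question of Burrell. The case $\theta=0$ is the sharp exceptional set estimate for Hausdorff dimension in every dimension and codimension, conjectured by Cholak, Cs\"ornyei, Lutz, Lutz, Mayordomo and Stull. The proof reduces the problem, one matrix entry at a time, to the planar theorem of Ren and Wang.
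\end{abstract}

\maketitle

\section{Introduction}

Let $\pi_V$ be orthogonal projection onto a subspace $V$ in the Grassmannian $G(n,m)$. By the theorems of Marstrand \cite{Mar} and Mattila \cite{Mat75}, a Borel set $E\subset\R^n$ satisfies $\hd\pi_VE=\min\{\hd E,m\}$ for almost all $V$. For $s\le\min\{\hd E,m\}$, the exceptional set $\{V:\hd\pi_VE<s\}$ has codimension at least $m-s$ by work of Kaufman \cite{Kau} and Mattila \cite{Mat75}, and at least $\hd E-s$ by work of Falconer \cite{Fal82}. The sharp bound in the plane was obtained by Ren and Wang \cite{RW}, building on Orponen and Shmerkin \cite{OS}. In higher dimensions, Gan found sharp bounds for some ranges of the parameters \cite{Gan24}, and showed that over prime fields the planar estimate implies the sharp estimate in all dimensions \cite{Gan25}. Cholak, Cs\"ornyei, Lutz, Lutz, Mayordomo and Stull \cite{CCLLMS} settled the Euclidean problem for $m=1$ and $m=n-1$ and conjectured a formula for all $m$. To our knowledge their conjecture has remained open for $2\le m\le n-2$. Related recent advances concern hyperplane incidences \cite{CS} and families of subspaces that satisfy a local non-concentration condition \cite{CSWZ}.

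For box-counting and packing dimensions the typical dimension of a projection is given by a dimension profile, and the bounds of Kaufman--Mattila and Falconer have analogues in terms of profiles, see \cite{FH,Fal21}. The intermediate dimensions $\dim_\theta$ of Falconer, Fraser and Kempton \cite{FFK} run from Hausdorff dimension at $\theta=0$ to box-counting dimension at $\theta=1$. Burrell, Falconer and Fraser \cite[Theorem 5.1]{BFF} introduced profiles $\dim_\theta^mE$ and proved that $\dim_\theta\pi_VE\le\dim_\theta^mE$ for all $V$, with equality for almost all $V$. Burrell \cite{Bur} extended the profiles to real indices, proved a bound of Kaufman--Mattila type for the exceptional set, and asked for the optimal bound of Falconer type. Bounds of Kaufman--Mattila type for intermediate dimensions of measures are given in \cite{ZZZZ}.

Here we obtain the sharp quantitative form of the theorem of \cite{BFF}. Write $\{u\}=u-\lfloor u\rfloor$ and $u_+=\max\{u,0\}$, and put
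\begin{equation}\label{cdef}
c(p,q)=(\lfloor p\rfloor+1)(\lfloor q\rfloor+1)-\big(1-\{p\}-\{q\}\big)_+\qquad(p,q\ge0).
\end{equation}
Theorem \ref{main} states that
\[
\hd\{V\in G(n,m):\dim_\theta\pi_VE<\dim_\theta^\lambda E-q\}\le m(n-m)-c(m+q-\lambda,\,q)
\]
throughout the non-trivial range of $\lambda$ and $q$, and that the right-hand side is best possible for each $\theta\in[0,1]$. The choice $\lambda=m$ strengthens the almost sure statement of \cite{BFF}, the choice $q=0$ is Burrell's bound, $\lambda=m+q$ answers his question, and $\theta=0$ proves the conjecture of \cite{CCLLMS}. These consequences are collected in the last section.

The only deep result that we use is the discretised theorem of Ren and Wang. We write projections as $(x,y)\mapsto x+Ay$ and select a range of scales on which the image is sparse and the fibres are spread out. After random rotations of the $x$ and $y$ variables, each entry of the matrix $A$, conditioned on the preceding entries, is the slope in a planar projection problem. Adding the planar bounds gives \eqref{cdef}.

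\section{Intermediate dimensions and dimension profiles}

We recall the definitions in the form given in \cite{BFF,Bur}. Let $E\subset\R^n$ be non-empty and bounded, let $\theta\in(0,1]$ and let $0<r<1$. Denote by $S^s_{r,\theta}(E)$ the infimum of $\sum_i|U_i|^s$ over covers of $E$ whose diameters satisfy $r\le|U_i|\le r^\theta$. The lower and upper limits as $r\to0$ of $\log S^s_{r,\theta}(E)/(-\log r)$ are strictly decreasing in $s$. Their zeros are the \emph{lower} and \emph{upper intermediate dimensions} $\lid E$ and $\uid E$. These are increasing and continuous in $\theta\in(0,1]$, are unchanged by taking closures or bi-Lipschitz images, and equal the box-counting dimensions $\lbd E$ and $\ubd E$ when $\theta=1$.

For $\lambda>0$ and $0\le s\le\lambda$ let
\[
\phi^{s,\lambda}_{r,\theta}(x)=\min\Big\{1,\ \frac{r^s}{|x|^s},\ \frac{r^{\theta(\lambda-s)+s}}{|x|^\lambda}\Big\},\qquad
\frac1{C^{s,\lambda}_{r,\theta}(E)}=\inf_\mu\iint\phi^{s,\lambda}_{r,\theta}(x-x')\,d\mu(x)\,d\mu(x'),
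\]
where $\mu$ ranges over probability measures on $\overline E$. The infimum is attained by an equilibrium measure $\mu$, whose potential $\int\phi^{s,\lambda}_{r,\theta}(x-x')\,d\mu(x')$ equals $1/C^{s,\lambda}_{r,\theta}(E)$ for $\mu$-almost all $x$. The lower and upper limits as $r\to0$ of
\[
\frac{\log C^{s,\lambda}_{r,\theta}(E)}{-\log r}-s
\]
are strictly decreasing in $s$, and each has a zero in $[0,\lambda]$. These zeros are the \emph{profiles} $\lid^\lambda E$ and $\uid^\lambda E$. Comparing kernels shows that they increase with $\theta$ and $\lambda$. They equal $\lid E$ and $\uid E$ when $\lambda=n$, by \cite[Theorem 4.1]{BFF}. For $\theta=0$ both intermediate dimensions are $\hd E$ and, as in \cite{Fal21}, both profiles are $\min\{\lambda,\hd E\}$.

Our upper bounds use the profiles through the following lemma.

\begin{lemma}\label{frost}
Let $\theta\in[0,1]$, and let $E$ be compact, or bounded and analytic if $\theta=0$. Suppose $0<d<\lid^\lambda E$. Then there is a constant $C$ such that, for all large integers $N$, some probability measure $\mu_N$ on $E$ satisfies
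\begin{equation}\label{frosteq}
\mu_N(Q)\le C\,2^{\lambda(b-a)-db}
\end{equation}
whenever $Q$ is a dyadic cube of side $2^{-a}$, $0\le a\le b$ and $\lfloor\theta N\rfloor\le b\le N$. If $0<d<\uid^\lambda E$, the same holds for infinitely many $N$. When $\theta=0$ the measure can be chosen independently of $N$.
\end{lemma}

\begin{proof}
If $\theta=0$, Frostman's lemma gives a measure with $\mu(Q)\le C2^{-da}$, and this implies \eqref{frosteq} because $d<\lambda$.

Let $\theta>0$ and $r=2^{-N}$. Changing $r$ by a bounded factor changes the capacity by a bounded factor. Hence $C^{d,\lambda}_{r,\theta}(E)\ge r^{-d}$ for all large $N$ in the lower case, and for infinitely many $N$ in the upper case. Let $\mu_N$ be the equilibrium measure. If $\mu_N(Q)>0$, the potential is at most $r^d$ at some point of $Q$, so
\[
\mu_N(Q)\le n^{\lambda/2}\max\big\{2^{-da},\ 2^{-\lambda a+\theta N(\lambda-d)}\big\}.
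\]
Since $a\le b$ and $\theta N\le b+1$, this gives \eqref{frosteq}.
\end{proof}

\section{Information at dyadic scales}\label{info}

We measure size by pointwise information. This plays the part that Kolmogorov complexity plays in the work of Lutz and Stull \cite{LS}. From now on logarithms are to base $2$.

Let $U$ be a random variable with finitely many values, and let $W$ be any random variable with values in a Euclidean space. The \emph{information} $I(U\mid W)\ge0$ is the random variable obtained by evaluating $-\log\PP(U=u\mid W)$ at $u=U$. We write $I(U)$ if there is no conditioning. The chain rule
\[
I(U,U'\mid W)=I(U\mid W)+I(U'\mid U,W)
\]
holds almost surely, and $I(U\mid W,W')=I(U\mid W)$ if $U$ and $W'$ are independent given $W$. We also use the following elementary fact. If $X$ and $A$ are independent given $W$, they remain so when a function of $(X,W)$ is adjoined to $W$, and this does not change the conditional law of $A$.

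For a vector or matrix $v$, let $[v]_k=2^{-k}\lfloor2^kv\rfloor$, taken in each coordinate. This is a corner of the dyadic cube $Q_k(v)$ of side $2^{-k}$ that contains $v$.

In this section and the next, all random variables and events depend on an integer $N$ that tends to infinity along some sequence. Exponents do not depend on $N$, and \emph{bounded} means bounded uniformly in $N$. A \emph{scale} is an integer in $[0,N]$, which may depend on $N$. Given an event $\Omega$, we say that $F\lesssim G$ \emph{on} $\Omega$ if for every $\epsilon>0$ there is an $\eta>0$ such that
\[
\PP\big(\Omega\cap\{F>G+\epsilon N\}\big)\le2^{-\eta N}\qquad\text{for all large }N.
\]
If $F$ and $G$ involve scales, this is required uniformly in the scales. We write $F\approx G$ if $F\lesssim G$ and $G\lesssim F$. If no event has been specified, $\Omega$ is the whole space. These relations can be added and chained, and they pass to smaller events and to subsequences. By the union bound they are preserved by maxima and minima over scales.

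Call $\Omega$ \emph{substantial} if $\PP(\Omega)=2^{-o(N)}$. Three observations will be used in proofs by contradiction.
\begin{itemize}
\item If $F\lesssim G$ fails on $\Omega$, then $\Omega\cap\{F>G+\epsilon N\}$ is substantial for some $\epsilon>0$, some subsequence and some choice of the scales involved.
\item A random scale is constant on some substantial part of any substantial event.
\item The relation $N\lesssim0$ is false on a substantial event.
\end{itemize}

We say that $U$ and $U'$ are \emph{equivalent given $W$} if, once $W$ is known, each determines the other up to a bounded number of possibilities.

\begin{lemma}\label{basic}
\textup{(i)} $I(U\mid W,W')\lesssim I(U\mid W)$.

\textup{(ii)} If $U$ takes $O(2^k)$ values for each value of $W$, then $I(U\mid W)\lesssim k$.

\textup{(iii)} If $U$ and $U'$ are equivalent given $W$, then $I(U\mid W)\approx I(U'\mid W)$, and $I(U''\mid U,W)\approx I(U''\mid U',W)$ for any $U''$ with finitely many values.
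\end{lemma}

\begin{proof}
Summing over the values of $U$ gives $\EE\,2^{I(U\mid W,W')-I(U\mid W)}\le1$ in (i), and $\EE\,2^{I(U\mid W)}=O(2^k)$ in (ii). Both parts follow from Markov's inequality. For (iii), the chain rule and (ii) give
\[
I(U\mid W)\le I(U'\mid W)+I(U\mid U',W)\lesssim I(U'\mid W),
\]
and the reverse holds by symmetry. The last claim follows by applying this to $(U,U'')$ and $(U',U'')$ and subtracting.
\end{proof}

The next lemma is Kaufman's averaging argument \cite{Kau}, with a different precision in each coordinate.

\begin{lemma}\label{rot}
Let $v$ be a bounded random vector in $\R^d$. Let $R$ be a Haar distributed orthogonal matrix, independent of $(v,W)$, and put $w=Rv$. Then for scales $b_1,\dots,b_d\le L$,
\[
I\big([w_1]_{b_1},\dots,[w_d]_{b_d}\mid R,W\big)\gtrsim\min_{0\le a\le L}\Big(I([v]_a\mid W)+\sum_{l=1}^d(b_l-a)_+\Big).
\]
\end{lemma}

\begin{proof}
Call the left and right sides $F$ and $G$, and put $e(a)=\sum_l(b_l-a)_+$. If $|u|\ge2^{-a-1}$ then
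\[
\PP\big(|(Ru)_l|\le2^{-b_l}\text{ for all }l\big)\le C2^{-e(a)}.
\]
Indeed, the cone joining the origin to the corresponding part of the unit sphere lies in a box with sides $2\min\{1,2^{a+1-b_l}\}$.

Let $\mu$ be the law of $v$ given $W$. Put $M_0=1$, and $M_a=\mu(B(v,2^{-a}))$ for $a\ge1$. We have
\[
2^{-F}\le\mu\big\{v':|(R(v'-v))_l|\le2^{-b_l}\text{ for all }l\big\}.
\]
Averaging over $R$ and splitting into dyadic annuli about $v$ gives
\[
\EE(2^{-F}\mid v,W)\le C\sum_{a=0}^L2^{-e(a)}M_a,
\]
where the innermost ball is included because $e(L)=0$. Therefore
\[
\EE\,2^{G-F}\le C\sum_{a=0}^L\EE\big(M_a2^{I([v]_a\mid W)}\big).
\]
The term $a=0$ is bounded because $v$ is bounded. For $a\ge1$ the expectation given $W$ is at most $\sum_Q\mu(3Q)\le3^d$, where $Q$ runs over the dyadic cubes of side $2^{-a}$. So $\EE\,2^{G-F}=O(N)$, and Markov's inequality completes the proof.
\end{proof}

We now state the theorem of Ren and Wang. A non-empty finite family of dyadic $\delta$-squares is a \emph{$(\delta,u,C)$-set} if each ball of radius $\rho\in[\delta,1]$ meets at most a proportion $C\rho^u$ of them. A \emph{dyadic $\delta$-tube} is the union of the lines whose pair (slope, intercept) lies in a given dyadic $\delta$-square in $[-1,1]\times\R$. A family of tubes is a $(\delta,t,C)$-set if the corresponding family of squares is one. Put
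\[
\psi(u,t)=\min\{u,\ (u+t)/2,\ 1\}.
\]

\begin{theorem}[{\cite[Theorem 4.1]{RW}}]\label{RW}
Given $u\in(0,2]$, $t\in(0,1]$ and $\epsilon>0$, there is an $\eta>0$ such that the following holds for all small dyadic $\delta$ and all $M\ge1$. Let $\mathcal P$ be a $(\delta,u,\delta^{-\eta})$-set of squares in $[0,1)^2$. For each $P\in\mathcal P$ let $\mathcal T(P)$ be a $(\delta,t,\delta^{-\eta})$-set of tubes meeting $P$, with $M\le\#\mathcal T(P)<2M$. Then
\[
\#\bigcup_{P\in\mathcal P}\mathcal T(P)\ge\delta^{-\psi(u,t)+\epsilon}M.
\]
\end{theorem}

In terms of information this reads as follows.

\begin{lemma}\label{RWinfo}
Let $u\in(0,2]$ and $t\in(0,1]$, and let $L$ be a scale. Let $X=(x,y)\in\R^2$ and $\beta\in\R$ be bounded and independent given $W$. If $I([X]_k\mid W)\gtrsim uk$ and $I([\beta]_k\mid W)\gtrsim tk$ on $\Omega$ for $k\le L$, then
\[
I([x+\beta y]_k\mid\beta,W)\gtrsim\psi(u,t)k\qquad\text{on $\Omega$ for }k\le L.
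\]
\end{lemma}

\begin{proof}
Write $\psi=\psi(u,t)$. By Lemma \ref{basic}(iii) we may make fixed affine changes in $x$, $y$ and $\beta$, and so assume that $X\in[0,1)^2$, that $|\beta|<1$, and that the projection is $x-\beta y$. Put $\hat X=(\hat x,\hat y)=[X]_k$, $\hat\beta=[\beta]_k$ and $\hat z=[\hat x-\hat\beta\hat y]_k$. Then
\[
I([x-\beta y]_k\mid\beta,W)\approx I(\hat z\mid\beta,W)=I(\hat z\mid\hat\beta,W).
\]
If the lemma fails, then along a subsequence $I(\hat z\mid\hat\beta,W)<\psi k-\epsilon N$ on a substantial part of $\Omega$, for some $\epsilon>0$ and some scale $k\le L$. This forces $k\ge\epsilon N$. Let $\delta=2^{-k}$, and let $2\eta$ be the exponent that Theorem \ref{RW} provides for $u$, $t$ and $\epsilon/2$.

The part of $\Omega$ where a hypothesis fails by more than $\eta k$ has exponentially small probability. Remove it, and then fix a suitable value of $W$. Now $\hat X$ and $\hat\beta$ are independent, with laws $\mu$ and $\nu$ say, and there is a set $\mathcal G$ of pairs $(\hat X,\hat\beta)$ with $(\mu\times\nu)(\mathcal G)\ge\delta^{o(1)}$ and the following properties.
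\begin{itemize}
\item[(a)] On $\mathcal G$ we have $\mu(Q_a(\hat X))\le\delta^{-\eta}2^{-ua}$ and $\nu(Q_a(\hat\beta))\le\delta^{-\eta}2^{-ta}$ for all $a\le k$.
\item[(b)] For each $\hat\beta$, at most $\delta^{-\psi+\epsilon}$ values of $\hat z$ arise from pairs in $\mathcal G$.
\end{itemize}
Here (b) holds because each such value has conditional probability at least $\delta^{\psi-\epsilon}$.

We refine $\mathcal G$ three times, keeping its measure at least $\delta^{o(1)}$. First discard the atoms of $\mu$ and $\nu$ of mass less than $\delta^3$, and pigeonhole so that $\mathcal G\subset\mathcal P_0\times\Theta$, where the atoms of $\mu$ in $\mathcal P_0$ have equal masses up to a factor $2$, as do the atoms of $\nu$ in $\Theta$. Next keep only those $\hat X$ whose section $\mathcal G(\hat X)\subset\Theta$ has $\nu$-measure at least $\frac12(\mu\times\nu)(\mathcal G)$. Finally pigeonhole so that $M\le\#\mathcal G(\hat X)<2M$ for some $M$. Let $\mathcal P$ be the set of remaining points $\hat X$. Then $\mu(\mathcal P)\ge\delta^{o(1)}$ and $M\ge\delta^{o(1)}\#\Theta$.

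By (a), the squares $Q_k(\hat X)$ with $\hat X\in\mathcal P$ form a $(\delta,u,\delta^{-2\eta})$-set for large $N$. Take $y$ as the horizontal coordinate. To each remaining pair attach the tube with parameter square $[\hat\beta,\hat\beta+\delta)\times[\hat z,\hat z+\delta)$, which contains $\hat X$. The tubes attached to one point have distinct slopes, and by (a) they form a $(\delta,t,\delta^{-2\eta})$-set. Theorem \ref{RW} gives at least $\delta^{-\psi+\epsilon/2}M$ tubes in total. By (b) there are at most $\delta^{-\psi+\epsilon}\#\Theta\le\delta^{-\psi+\epsilon-o(1)}M$, a contradiction.
\end{proof}

\section{Information and projections}\label{core}

Throughout this section $s\in(0,m)$ and $q\in(0,n-m)$ are not integers, and
\[
\kappa=m(n-m)-c(m-s,q).
\]
We consider a bounded random point $X=(x,y)\in\R^m\times\R^{n-m}$ and a bounded random $m\times(n-m)$ matrix $A$, and we put $z=x+Ay$. The aim of the section is the following inequality.

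\begin{theorem}\label{infoproj}
Suppose that $X$ and $A$ are independent and that, for some $t>\kappa$, we have $I([A]_k)\gtrsim tk$ for all scales $k$. Then for all scales $b$,
\[
I([z]_b\mid A)\gtrsim\min_{0\le a\le b}\big(I([X]_a)+(s+q)(b-a)\big)-qb.
\]
\end{theorem}

We will deduce this from the next proposition by a choice of scales. Its first hypothesis says that the image is at most $s$-dimensional inside every ball. Its second says that the fibres are at least $q$-dimensional at every resolution.

\begin{prop}\label{matrix}
Let $X$ and $A$ be independent given $W$, and let $L$ be a scale. Suppose that on $\Omega$, for $k\le L$,
\begin{equation}\label{hyp}
I([z]_L\mid[z]_k,A,W)\lesssim s(L-k),\qquad I([y]_k\mid[z]_L,A,W)\gtrsim qk.
\end{equation}
Then $I([A]_L\mid W)\lesssim\kappa L$ on $\Omega$.
\end{prop}

We begin with the planar case. Related rescaling arguments for incidence problems appear in \cite{DW,CSWZ}.

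\begin{lemma}\label{planar}
Let $0\le\sigma<1$ and $0<\tau\le1$, and let $L$ be a scale. Let $(x,y)\in\R^2$ and $\beta\in\R$ be bounded and independent given $W$, and put $z=x+\beta y$. Suppose that on $\Omega$, for $k\le L$,
\[
I([z]_L\mid[z]_k,\beta,W)\lesssim\sigma(L-k),\qquad I([y]_k\mid[z]_L,\beta,W)\gtrsim\tau k.
\]
Then $I([\beta]_L\mid W)\lesssim(\sigma-\tau)_+L$ on $\Omega$.
\end{lemma}

\begin{proof}
Put $g(k)=I([\beta]_k\mid W)$. Since $L\le N$, it is enough to prove $g(L)\lesssim tL$ for each fixed $t$ with $(\sigma-\tau)_+<t<1$. If this fails, we may pass to a subsequence and shrink $\Omega$ so that $\Omega$ is substantial and $g(L)>tL+\epsilon N$ on $\Omega$. Let $\ell$ minimise $g(k)-tk$ over $0\le k\le L$. Shrinking $\Omega$ again, we may take $\ell$ to be non-random. All relations below are on $\Omega$. Put $L'=L-\ell$. Since $g(\ell)-t\ell\le g(0)\lesssim0$ and $g(L)-g(\ell)\lesssim L'$, we have
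\begin{equation}\label{long}
\epsilon N\lesssim L'.
\end{equation}

We magnify a tube of width $2^{-\ell}$. Let $\beta_0=[\beta]_\ell$, $z_0=[x+\beta_0y]_\ell$ and $W'=(W,\beta_0,z_0)$, and put
\[
x'=2^\ell(x+\beta_0y-z_0),\qquad\beta'=2^\ell(\beta-\beta_0),\qquad z'=x'+\beta'y=2^\ell(z-z_0).
\]
Adjoining first $\beta_0$ and then $z_0$ to $W$, we see that the bounded variables $X'=(x',y)$ and $\beta'$ are independent given $W'$, and that
\begin{equation}\label{slopes}
I([\beta']_k\mid W')=I([\beta]_{\ell+k}\mid\beta_0,W)=g(\ell+k)-g(\ell)\ge tk\qquad(k\le L').
\end{equation}

Conditioning on $(\beta',W')$ is the same as conditioning on $(z_0,\beta,W)$. Given $(\beta,W)$, the variable $z_0$ is equivalent to $[z]_\ell$, and $(z_0,[z']_k)$ is equivalent to $[z]_{\ell+k}$. So Lemma \ref{basic} and the hypotheses give
\begin{equation}\label{small}
I([z']_{L'}\mid\beta',W')\approx I([z]_L\mid[z]_\ell,\beta,W)\lesssim\sigma L'
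\end{equation}
and, for $k\le L'$,
\[
I([y]_k\mid[z']_k,\beta',W')\approx I([y]_k\mid[z]_{\ell+k},\beta,W)\gtrsim I([y]_k\mid[z]_L,\beta,W)\gtrsim\tau k.
\]
As $[X']_k$ is equivalent to $([z']_k,[y]_k)$ given $(\beta',W')$, the chain rule yields
\begin{equation}\label{boot}
I([X']_k\mid W')=I([X']_k\mid\beta',W')\gtrsim I([z']_k\mid\beta',W')+\tau k\qquad(k\le L').
\end{equation}

Call $h\in[0,1]$ admissible if $I([z']_k\mid\beta',W')\gtrsim hk$ for $k\le L'$. Clearly $0$ is admissible. If $h$ is admissible, then so is $\psi(h+\tau,t)$, by \eqref{slopes}, \eqref{boot} and Lemma \ref{RWinfo}. When $h\le\sigma$, this new value either equals $1$ or exceeds $h$ by at least $\min\{\tau,(\tau+t-\sigma)/2\}>0$. After finitely many steps we reach an admissible $h>\sigma$. Then \eqref{small} gives $L'\lesssim0$, which contradicts \eqref{long}.
\end{proof}

Generic projections and slices are also the means of reduction to the plane in \cite{CCLLMS}. In the next proof they are applied separately to the image and to the fibres, and the set of directions is split by the chain rule.

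\begin{proof}[Proof of Proposition \ref{matrix}]
All relations are on $\Omega$. Enlarge the probability space by Haar distributed matrices $R\in O(m)$ and $R'\in O(n-m)$, independent of each other and of everything else. Put
\[
\wt W=(W,R,R'),\quad\wt x=Rx,\quad\wt y=R'y,\quad\wt A=RA(R')^{-1},\quad\wt z=Rz=\wt x+\wt A\wt y.
\]
We write $v_{<i}$ for $(v_1,\dots,v_{i-1})$, and similarly $v_{\le i}$. For integers $i$ and $j$ with
\begin{equation}\label{block}
\lfloor s\rfloor+1\le i\le m,\qquad1\le j\le\lfloor q\rfloor+1,
\end{equation}
set $\sigma_i=(s-i+1)_+\in[0,1)$ and $\tau_j=\min\{1,q-j+1\}\in(0,1]$.

\medskip
\emph{Step 1: single coordinates.} We claim that for $k\le L$,
\begin{align}
I\big([\wt z_i]_L\mid[\wt z_i]_k,[\wt z_{<i}]_L,A,\wt W\big)&\lesssim\sigma_i(L-k),\label{zi}\\
I\big([\wt y_j]_k\mid[\wt y_{<j}]_L,[\wt z]_L,A,\wt W\big)&\gtrsim\tau_jk.\label{yj}
\end{align}
The left side of \eqref{zi} is at most
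\[
I([\wt z]_L\mid A,\wt W)-I([\wt z_i]_k,[\wt z_{<i}]_L\mid A,\wt W).
\]
The first term is $\approx I([z]_L\mid A,W)$. To the second we apply Lemma \ref{rot}, with $v=z$, conditioning variable $(A,W,R')$ and precisions $(L,\dots,L,k,0,\dots,0)$. Coordinates at precision $0$ can be dropped, by Lemma \ref{basic}(iii). By the first part of \eqref{hyp}, the difference is then
\[
\lesssim\max_{0\le a\le L}\big(s(L-a)-(i-1)(L-a)-(k-a)_+\big)\le\sigma_i(L-k).
\]

For \eqref{yj}, apply Lemma \ref{rot} with $v=y$, rotation $R'$ and conditioning variable $([z]_L,A,W,R)$. By the second part of \eqref{hyp},
\begin{align*}
I\big([\wt y_j]_k,[\wt y_{<j}]_L\mid[z]_L,A,\wt W\big)
&\gtrsim\min_{0\le a\le L}\big(qa+(j-1)(L-a)+(k-a)_+\big)\\
&\ge(j-1)L+\tau_jk.
\end{align*}
Now subtract $I([\wt y_{<j}]_L\mid[z]_L,A,\wt W)\lesssim(j-1)L$, and replace $[z]_L$ by the equivalent variable $[\wt z]_L$. This gives \eqref{yj}.

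\medskip
\emph{Step 2: discretising the matrix.} Let $\alpha=[\wt A]_L$ and $\zeta=\wt x+\alpha\wt y$. Since $|\zeta-\wt z|=O(2^{-L})$, we may replace $\wt z$ by $\zeta$ in \eqref{zi} and \eqref{yj}. The variables in square brackets are then functions of $(X,\alpha,\wt W)$. Also $X$ and $A$ are independent given $(\alpha,\wt W)$, so conditioning on $A$ may be replaced by conditioning on $\alpha$. Thus
\begin{align}
I\big([\zeta_i]_L\mid[\zeta_i]_k,[\zeta_{<i}]_L,\alpha,\wt W\big)&\lesssim\sigma_i(L-k),\label{zi2}\\
I\big([\wt y_j]_k\mid[\wt y_{<j}]_L,[\zeta]_L,\alpha,\wt W\big)&\gtrsim\tau_jk.\label{yj2}
\end{align}

\medskip
\emph{Step 3: single entries.} List the entries of $\alpha$ row by row from the top, reading each row from right to left. Let $\Gamma_{ij}$ be the list of entries that precede $\alpha_{ij}$. It consists of the first $i-1$ rows and the entries $\alpha_{il}$ with $l>j$. Fix $(i,j)$ as in \eqref{block} and put
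\[
W^*=\big(\wt W,\ \Gamma_{ij},\ [\zeta_{<i}]_L,\ [\wt y_{<j}]_L\big).
\]
The last two components are functions of $(X,\Gamma_{ij},\wt W)$. Hence $X$ and $\alpha$ are independent given $W^*$, and the law of $\alpha$ given $W^*$ equals its law given $(\Gamma_{ij},\wt W)$. Define
\[
x^*=\wt x_i+\sum_{l>j}\alpha_{il}\wt y_l,\qquad y^*=\wt y_j,\qquad\beta=\alpha_{ij},\qquad z^*=x^*+\beta y^*.
\]
The point $(x^*,y^*)$ is a function of $(X,W^*)$, so it is independent of $\alpha$ given $W^*$. In particular, for information about $y^*$ and $z^*$, conditioning on $(\beta,W^*)$ has the same effect as conditioning on $(\alpha,W^*)$. Given $(\alpha,W^*)$, the difference
\[
\zeta_i-z^*=\sum_{l<j}\alpha_{il}\wt y_l
\]
is known to within $O(2^{-L})$, so $[z^*]_k$ is equivalent to $[\zeta_i]_k$ for every $k\le L$. Therefore
\begin{align*}
I([z^*]_L\mid[z^*]_k,\beta,W^*)&\approx I\big([\zeta_i]_L\mid[\zeta_i]_k,[\zeta_{<i}]_L,[\wt y_{<j}]_L,\alpha,\wt W\big)\lesssim\sigma_i(L-k),\\
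I([y^*]_k\mid[z^*]_L,\beta,W^*)&\approx I\big([\wt y_j]_k\mid[\wt y_{<j}]_L,[\zeta_{\le i}]_L,\alpha,\wt W\big)\gtrsim\tau_jk.
\end{align*}
The final inequalities follow from Lemma \ref{basic}(i), since the first line has more conditioning than \eqref{zi2} and the second has less than \eqref{yj2}. Lemma \ref{planar} now gives
\begin{equation}\label{entry}
I(\alpha_{ij}\mid\Gamma_{ij},\wt W)=I([\beta]_L\mid W^*)\lesssim(\sigma_i-\tau_j)_+L.
\end{equation}

\medskip
\emph{Step 4: summation.} Let $p=m-s$. The block \eqref{block} contains $(\lfloor p\rfloor+1)(\lfloor q\rfloor+1)$ pairs. The coefficient $(\sigma_i-\tau_j)_+$ vanishes unless $i=\lfloor s\rfloor+1$ and $j=\lfloor q\rfloor+1$, where it equals $(\{s\}-\{q\})_+=(1-\{p\}-\{q\})_+$. Outside the block we use the trivial bound $I(\alpha_{ij}\mid\Gamma_{ij},\wt W)\lesssim L$. By the chain rule and \eqref{entry},
\[
I([A]_L\mid W)=I([A]_L\mid\wt W)\approx I(\alpha\mid\wt W)=\sum_{i,j}I(\alpha_{ij}\mid\Gamma_{ij},\wt W)\lesssim\kappa L.\qedhere
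\]
\end{proof}

It remains to find scales at which \eqref{hyp} holds. Selecting scales by means of a branching function is a familiar device, see \cite{KS,OS,RW}. We use a function of two scales, whose minimum gives both parts of \eqref{hyp} at once.

\begin{proof}[Proof of Theorem \ref{infoproj}]
For scales $a\le b$ let
\[
\Psi(a,b)=I([y]_a,[z]_b\mid A)-qa-sb.
\]
Then $\Psi(a,a)\approx I([X]_a)-(s+q)a$ and $\Psi(0,b)\approx I([z]_b\mid A)-sb$. So the theorem asserts that $\min_{a\le b}\Psi(a,a)\lesssim\Psi(0,b)$. If this is false, then along a subsequence there are $\epsilon>0$, a scale $b_*$ and a substantial event $\Omega$ on which
\[
\Psi(0,b_*)+\epsilon N<\Psi(a,a)\qquad\text{for all }a\le b_*.
\]
Let $(a,b)$ minimise $\Psi$ over $0\le a\le b\le b_*$. Shrinking $\Omega$, we may take this pair to be non-random. Put $L=b-a$. On $\Omega$ we have $\Psi(a,a)-sL\le\Psi(a,b)\le\Psi(0,b_*)$, and so $sL>\epsilon N$.

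For $k\le L$, comparing $\Psi(a,b)$ with $\Psi(a,a+k)$ and with $\Psi(a+k,b)$ gives, on $\Omega$,
\begin{equation}\label{compare}
\begin{aligned}
I([y]_a,[z]_b\mid A)-I([y]_a,[z]_{a+k}\mid A)&\le s(L-k),\\
I([y]_{a+k},[z]_b\mid A)-I([y]_a,[z]_b\mid A)&\ge qk.
\end{aligned}
\end{equation}
Let $W=[X]_a$, $X'=(x',y')=2^a(X-W)$ and $z'=x'+Ay'$. For $k,l\le L$, the variables $([y]_{a+k},[z]_{a+l})$ and $(W,[y']_k,[z']_l)$ are equivalent given $A$. Hence
\[
I([y]_{a+k},[z]_{a+l}\mid A)\approx I(W)+I([y']_k,[z']_l\mid A,W).
\]
Since $[y']_0=0$, substituting this into \eqref{compare} gives \eqref{hyp} for $X'$, $A$ and $W$. As $A$ is independent of $(X',W)$, Proposition \ref{matrix} yields
\[
tL\lesssim I([A]_L)=I([A]_L\mid W)\lesssim\kappa L\qquad\text{on }\Omega.
\]
This is impossible, because $t>\kappa$, $L>\epsilon N/s$ and $\Omega$ is substantial.
\end{proof}

\section{Exceptional sets of projections}\label{projsec}

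We can now state and prove the main result. The function $c$ is defined in \eqref{cdef}.

\begin{theorem}\label{main}
Let $1\le m<n$, $0\le q<n-m$ and $q<\lambda\le m+q$, and put $p=m+q-\lambda$. For every non-empty bounded analytic set $E\subset\R^n$, each of the sets
\begin{gather*}
\big\{V\in G(n,m):\ \lid\pi_VE<\lid^\lambda E-q\ \text{ for some }\theta\in[0,1]\big\},\\
\big\{V\in G(n,m):\ \uid\pi_VE<\uid^\lambda E-q\ \text{ for some }\theta\in[0,1]\big\}
\end{gather*}
has Hausdorff dimension at most
\[
m(n-m)-c(p,q).
\]
If $\theta=0$ is excluded, $E$ need not be analytic. In both cases the bound is best possible, even if $\theta$ is restricted to any single value in $[0,1]$.
\end{theorem}

The remaining values of $\lambda\in(0,n]$ and $q\ge0$ are trivial. The sets are empty if $\lambda\le q$. They are also empty if $q\ge n-m$, since a projection lowers intermediate dimensions by at most $n-m$. If $\lambda>m+q$ and $E$ is a cube, they are all of $G(n,m)$.

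We work in coordinates. For an $m\times(n-m)$ matrix $A$, let $T_A(x,y)=x+Ay$ and $V_A=(\ker T_A)^\perp$. The sets $T_AE$ and $\pi_{V_A}E$ differ by a linear isomorphism, so they have the same dimensions. Let $\mathcal A$ be the cube of matrices with entries in $[-1,1]$. The map $A\mapsto V_A$ is bi-Lipschitz on $\mathcal A$, and finitely many rotations of its image cover $G(n,m)$. Since profiles are invariant under rotations, it is enough to estimate the set of exceptional $A\in\mathcal A$.

The first lemma restates Theorem \ref{infoproj} for measures.

\begin{lemma}\label{meas}
Let $s\in(0,m)$ and $q'\in(0,n-m)$ be non-integers, and let $\lambda=s+q'$. For $N$ in an infinite set of positive integers, let $\mu_N$ be probability measures on a fixed bounded subset of $\R^n$. Then there is a set $H\subset\mathcal A$ with
\[
\hd H\le m(n-m)-c(m-s,q')
\]
and the following property. If $A\in\mathcal A\setminus H$ and $\epsilon>0$, then for all large $N$, every $X$ outside a set of $\mu_N$-measure at most $N^{-2}$ satisfies
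\begin{equation}\label{good}
(T_A\mu_N)\big(Q_b(T_AX)\big)\le2^{\epsilon N+q'b}\max_{0\le a\le b}2^{-\lambda(b-a)}\mu_N(Q_a(X))\qquad(0\le b\le N).
\end{equation}
\end{lemma}

\begin{proof}
Let $H_{N,\epsilon}$ be the set of $A\in\mathcal A$ for which \eqref{good} fails on a set of $\mu_N$-measure greater than $N^{-2}$, and let $H=\bigcup_{l\ge1}\limsup_NH_{N,1/l}$. This is a Borel set with the required property. Suppose that $\hd H>t>m(n-m)-c(m-s,q')$. By Frostman's lemma, $H$ carries a probability measure $\nu$ with $\nu(Q_k(A))\le C2^{-tk}$ for all $A$ and $k$. Apply Theorem \ref{infoproj} with $(X,A)$ distributed according to $\mu_N\times\nu$. It shows that, for large $N$, \eqref{good} fails with probability at most $2^{-\eta N}$, where $\eta=\eta(\epsilon)>0$. Thus $\nu(H_{N,\epsilon})\le N^22^{-\eta N}$. The Borel--Cantelli lemma gives $\nu(H)=0$, a contradiction.
\end{proof}

The second lemma supplies the examples. Their product structure is that of the Hausdorff dimension examples in \cite{CCLLMS}, see also \cite{Gan24}. The planar factor is a version of the arithmetic construction of Kaufman and Mattila \cite{KM}. We repeat it over many consecutive scales, in the spirit of \cite{OR}, so that upper box-counting dimension can be controlled.

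\begin{lemma}\label{example}
Let $\lambda$, $p$ and $q$ be as in Theorem \ref{main}. For all small $\epsilon>0$ there are compact sets $E,E'\subset\R^n$ and a non-empty set $\mathcal V\subset G(n,m)$ such that
\begin{itemize}
\item[(i)] $\hd\mathcal V\ge m(n-m)-c(p,q)-2\epsilon$;
\item[(ii)] $\lid^\lambda E=\lambda$ for $\theta\in[0,1]$, and $\uid^\lambda E'=\lambda$ for $\theta\in(0,1]$;
\item[(iii)] $\lbd\pi_VE\le\lambda-q-\epsilon$ and $\ubd\pi_VE'\le\lambda-q-\epsilon$ for all $V\in\mathcal V$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $L_k=2^{5^k}$, so that $L_{k+1}=L_k^5$. For $u\in[0,1)$ define the sets of integers
\begin{gather*}
P_k(u)=\{lL_k+i:\ l\ge0,\ 1\le i\le\lceil uL_k\rceil\},\\
D(u)=\bigcup_{k\ge1}P_k(u)\cap(L_{k-1}^4,L_k^4],\qquad D'(u)=\bigcup_{k\ge1}P_k(u)\cap(L_k^2,L_k^3].
\end{gather*}
Let $K(u)$ be the set of sums $\sum_{i\in D(u)}e_i2^{-i}$ with $e_i\in\{0,1\}$, and define $K'(u)\subset K(u)$ in the same way from $D'(u)$. Note that $K(0)=\{0\}$.

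The set $P_k(u)$ has at least $ua$ elements in $[1,a]$ for each integer $a$, and it contains every positive integer up to $uL_k$. Since $L_{k-1}^4=o(L_k)$, it follows that
\begin{equation}\label{density}
\#(D(u)\cap[1,a])\ge ua-o(a),\qquad\#(D'(u)\cap[1,a])\ge ua-L_k^2\ \text{ if }a\le L_k^3,
\end{equation}
and that $D(u)\cap[1,L_k^4]\subset P_k(u)$ for large $k$. In particular $\hd K(u)\ge u$.

Put $\sigma=1-\{p\}-\epsilon$ and $\tau=\{q\}+\epsilon$, both of which lie in $(0,1)$. Put $i_0=m-\lfloor p\rfloor$ and $j_0=\lfloor q\rfloor+1$, and let
\[
E=\big([0,1]^{i_0-1}\times K(\sigma)\times\{0\}^{m-i_0}\big)\times\big([0,1]^{j_0-1}\times K(\tau)\times\{0\}^{n-m-j_0}\big).
\]
Define $E'$ in the same way with $K'$ in place of $K$. Let $\mathcal V$ consist of the subspaces $V_A$ for which $A\in\mathcal A$ vanishes on the block $i\ge i_0$, $j\le j_0$, except that the corner entry $\beta=A_{i_0j_0}$ may be any element of $K((\sigma-\tau)_+)$. The block has $(\lfloor p\rfloor+1)(\lfloor q\rfloor+1)$ entries, so (i) holds.

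For (ii), note that $(i_0-1+\sigma)+(j_0-1+\tau)=\lambda$. Give $E$ and $E'$ the measures obtained by choosing all free binary digits independently and uniformly. By \eqref{density}, balls of radius $2^{-a}$ have measure at most $2^{-\lambda a+o(N)}$, uniformly for $a\le N$. For $E$ this holds as $N\to\infty$, and for $E'$ it holds along $N=L_k^3$. Summing over annuli, the potentials with respect to $\phi^{\lambda,\lambda}_{r,\theta}(x)=\min\{1,(r/|x|)^\lambda\}$ are everywhere at most $r^{\lambda-o(1)}$ for these $r=2^{-N}$. This proves (ii) for $\theta>0$. The same bound on balls gives $\hd E\ge\lambda$, which is the case $\theta=0$.

For (iii), let $V_A\in\mathcal V$. Then $T_AE$ is a bounded subset of
\[
\R^{i_0-1}\times\big(K(\sigma)+\beta K(\tau)\big)\times\{0\}^{m-i_0},
\]
and likewise for $E'$. Since $i_0-1+\sigma=\lambda-q-\epsilon$, it suffices to show that
\begin{equation}\label{sums}
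\lbd\big(K(\sigma)+\beta K(\tau)\big)\le\sigma,\qquad\ubd\big(K'(\sigma)+\beta K'(\tau)\big)\le\sigma.
\end{equation}
Let $k$ be large, write $L=L_k$, and let $h$ be an integer with $L\le h\le L^3$. Every element of $K(u)$ is within $2^{-hL}$ of a sum $\sum_{l<h}w_l2^{-lL}$ in which each $w_l\in[0,1)$ is a multiple of $2^{-\lceil uL\rceil}$. If $\sigma\le\tau$ then $\beta=0$, and otherwise $\lceil(\sigma-\tau)L\rceil+\lceil\tau L\rceil\le\lceil\sigma L\rceil+1$. Multiplying out, we see that every element of $K(\sigma)+\beta K(\tau)$ is within $O(h2^{-hL})$ of a sum $\sum_{l<h}w_l2^{-lL}$ in which each $w_l\in[0,h+1)$ is a multiple of $2^{-\lceil\sigma L\rceil-1}$. The number of such sums is at most
\[
\big((h+1)2^{\sigma L+2}\big)^h=2^{(\sigma+o(1))hL}.
\]
Taking $h=\lceil N/L\rceil$, we conclude that $K(\sigma)+\beta K(\tau)$ can be covered by $2^{(\sigma+o(1))N}$ intervals of length $2^{-N}$ whenever $L_k^2\le N\le L_k^4$. This proves the first part of \eqref{sums}, and it also bounds the covering numbers of the subset $K'(\sigma)+\beta K'(\tau)$ at these scales. In the remaining range $L_k^4\le N\le L_{k+1}^2$, each of $K'(\sigma)$ and $K'(\tau)$ is covered by $2^{L_k^3}=2^{o(N)}$ intervals of length $2^{-N}$. The second part of \eqref{sums} follows.
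\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Lemma \ref{example} shows that the bounds are best possible. Indeed $\lid\le\lbd$ and $\uid\le\ubd$, and for $\theta=0$ the set $E$ serves in both cases.

We turn to the upper bounds. Write $\dim_\theta$ for either $\lid$ or $\uid$. The dimension $\dim_\theta\pi_VE$ is continuous in $\theta\in(0,1]$ and the profile is increasing in $\theta$. So a subspace that is exceptional for some $\theta$ is exceptional for a rational $\theta$, and we may fix $\theta$. If $\theta>0$ we replace $E$ by its closure.

Take $q'>q$ so close to $q$ that $q'\in(0,n-m)$ and $s=\lambda-q'\in(0,m)$ are non-integers, with $\lfloor q'\rfloor=\lfloor q\rfloor$ and $\lfloor m-s\rfloor=\lfloor p\rfloor$. Then $c(m-s,q')\ge c(p,q)$. Let $q'<d<\dim_\theta^\lambda E$. By taking a countable union over $q'$ and $d$, it is enough to prove that
\begin{equation}\label{goal}
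\hd\{A\in\mathcal A:\dim_\theta T_AE<d-q'\}\le m(n-m)-c(m-s,q').
\end{equation}

Let $\mu_N$ be the measures given by Lemma \ref{frost}, and let $H$ be the set given by Lemma \ref{meas}. Fix $A\in\mathcal A\setminus H$ and $\epsilon>0$. By \eqref{frosteq} and \eqref{good}, for all large $N$ for which $\mu_N$ is defined there is a set $F_N\subset E$ with $\mu_N(F_N)\ge1-N^{-2}$ such that
\begin{equation}\label{mass}
(T_A\mu_N)\big(Q_b(T_AX)\big)\le C2^{\epsilon N}2^{-(d-q')b}\qquad(X\in F_N,\ \lfloor\theta N\rfloor\le b\le N).
\end{equation}

Suppose first that $\theta>0$. Let $2^{-N}\le r\le2^{1-N}$, and let $\{U_i\}$ be a cover of $T_AE$ with $r\le|U_i|\le r^\theta$. Each $U_i$ is covered by $O(1)$ dyadic cubes of a side $2^{-b}$ comparable to $|U_i|$, with $\lfloor\theta N\rfloor\le b\le N$. Applying \eqref{mass} to those cubes that meet $T_AF_N$ gives
\[
\tfrac12\le\mu_N(F_N)\le C'r^{-\epsilon}\sum_i|U_i|^{d-q'}.
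\]
Thus $S^{d-q'}_{r,\theta}(T_AE)\ge r^\epsilon/(2C')$. This holds for all small $r$ in the lower case, and for arbitrarily small $r$ in the upper case. As $\epsilon$ is arbitrary, $\dim_\theta T_AE\ge d-q'$.

Now suppose that $\theta=0$, so that $\mu_N=\mu$ for all $N$. By the Borel--Cantelli lemma, $\mu$-almost every $X$ lies in $F_N$ for all large $N$. Taking $b=N$ in \eqref{mass} and using the mass distribution principle gives $\hd T_AE\ge d-q'-\epsilon$. Again $\epsilon$ is arbitrary.

In both cases the set in \eqref{goal} is contained in $H$, which proves \eqref{goal}.
\end{proof}

\section{Observations and applications}

We first take $\lambda=m$. Together with the inequality $\dim_\theta\pi_VE\le\dim_\theta^mE$ of \cite[Theorem 5.1]{BFF}, valid for all $V$, this shows how rarely a projection falls a given amount below its typical dimension.

\begin{cor}\label{typical}
Let $E\subset\R^n$ be non-empty and bounded, and let $0<q<\min\{m,n-m\}$. For all $V\in G(n,m)$ outside a set of Hausdorff dimension at most
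\[
m(n-m)-(\lfloor q\rfloor+1)^2+(1-2\{q\})_+,
\]
we have $\lid^mE-q\le\lid\pi_VE\le\lid^mE$ for all $\theta\in(0,1]$, and likewise for upper dimensions. The bound is best possible.
\end{cor}

The codimension is $2q$ when $q\le\frac12$, and it grows quadratically in $q$. For comparison, Burrell's bound \cite{Bur} gives codimension $q$ for a set of Hausdorff dimension $m$. Sets of positive codimension are null for the invariant measure on $G(n,m)$, so letting $q\to0$ recovers the almost sure equality in \cite[Theorem 5.1]{BFF}.

Since $c(p,0)=p$, the case $q=0$ of Theorem \ref{main} is Burrell's bound. At the other edge of the range we have $c(0,q)=q$. This answers the question posed in \cite{Bur}. The upper bound for $\theta=1$ is due to Falconer \cite{Fal21}.

\begin{cor}
Let $E\subset\R^n$ be non-empty and bounded, let $\theta\in(0,1]$ and let $0\le q<n-m$. Then
\[
\hd\{V\in G(n,m):\lid\pi_VE<\lid^{m+q}E-q\}\le m(n-m)-q,
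\]
and likewise for upper dimensions. Both bounds are best possible.
\end{cor}

The next consequence involves only Hausdorff dimension.

\begin{cor}\label{haus}
Let $E\subset\R^n$ be analytic with $\hd E=a$, and let $\max\{0,a-n+m\}<s\le\min\{a,m\}$. Then the Hausdorff dimension of $\{V\in G(n,m):\hd\pi_VE<s\}$ is at most
\[
m(n-m)-(\lfloor a-s\rfloor+1)(m-\lceil s\rceil+1)+\big(\lfloor a-s\rfloor+2s-a-\lceil s\rceil+1\big)_+.
\]
\end{cor}

\begin{proof}
Take $\theta=0$, $\lambda=a$ and $q=a-s$, so that $p=m-s$. The displayed number equals $m(n-m)-c(p,q)$. Let $E_k=E\cap B(0,k)$, so that $\hd E_k\to a$. If $\hd\pi_VE<s$, then $\hd\pi_VE_k<\hd E_k-q$ for large $k$. Now apply Theorem \ref{main} to each non-empty $E_k$ and take the union of the exceptional sets.
\end{proof}

The bound in Corollary \ref{haus} is the number $S_{n,m}(a,s)$ of \cite{CCLLMS}. It is proved there that the supremum of the dimensions of these exceptional sets, over analytic $E$ of dimension $a$, is at least $S_{n,m}(a,s)$, and equality is conjectured. Corollary \ref{haus} proves that conjecture.

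The method also applies to packing dimension. Following Falconer and Howroyd \cite{FH}, let $\pd^\lambda E$ be the supremum of those $d$ for which some compactly supported probability measure $\mu$ on $E$ satisfies
\begin{equation}\label{packdef}
\liminf_{r\to0}r^{-d}\int\min\{1,(r/|X-X'|)^\lambda\}\,d\mu(X')=0\qquad\text{for $\mu$-almost all }X.
\end{equation}

\begin{cor}
Let $\lambda$, $p$ and $q$ be as in Theorem \ref{main}, and let $E\subset\R^n$ be non-empty and analytic. Then
\[
\hd\{V\in G(n,m):\pd\pi_VE<\pd^\lambda E-q\}\le m(n-m)-c(p,q),
\]
and the bound is best possible.
\end{cor}

\begin{proof}
Let $\mu$ satisfy \eqref{packdef}. For $\mu$-almost all $X$ there are infinitely many $N$ with $\max_{a\le N}2^{-\lambda(N-a)}\mu(Q_a(X))\le2^{-dN}$. Choose $q'$ and $s$ as in the proof of Theorem \ref{main}, and apply Lemma \ref{meas} with $\mu_N=\mu$ and $b=N$. For $A\notin H$, the Borel--Cantelli lemma gives
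\[
\limsup_{N\to\infty}\frac{-\log(T_A\mu)(Q_N(T_AX))}{N}\ge d-q'\qquad\text{for $\mu$-almost all }X.
\]
Hence $\pd T_AE\ge d-q'$, and the bound follows by taking a countable union over $d$ and $q'$. For sharpness, the potential estimate in the proof of Lemma \ref{example} shows that $\pd^\lambda E'\ge\lambda$, while $\pd\pi_VE'\le\ubd\pi_VE'<\lambda-q$ for all $V\in\mathcal V$.
\end{proof}

Finally, the extremal sets in Lemma \ref{example} have profile equal to $\lambda$. For $\theta>0$ one may also prescribe a smaller value of the profile and ask for the best bound within that class of sets. Theorem \ref{main} applies to such classes, but we do not claim that it is sharp for each of them.

\end{document}
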